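\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{cyr}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sha}{\mathord}{cyr}{"58}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newcommand{\para}{\subsection{}}
\renewcommand{\theenumi}{\roman{enumi}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Fq}{\mathbb F_q}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\bP}{\mathbf P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
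\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\geom}{\mathrm{geom}}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Van}{Van}
\DeclareMathOperator{\Inv}{Inv}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title[A local-global theorem in characteristic $p$]{A local-global theorem for abelian varieties over a curve in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be an infinite finitely generated field of characteristic $p$, for instance a global function field. We prove that a family of torsors under abelian varieties over a smooth $k$-variety has a rational section as soon as its closed fibers have rational points. In particular the Tate--Shafarevich group of Sa\"{\i}di and Tamagawa vanishes, $p$-part included, for every abelian variety over the function field of a $k$-curve.
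\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Consider a smooth curve $C$ over a field $k$ and an abelian variety $A$ over its function field $K$. The completions $K_c$ of $K$ at the closed points of $C$ define a Tate--Shafarevich group
$$\Sha_C(A)=\ker\Big(H^1(K,A)\to\prod_{c}H^1(K_c,A)\Big).$$
If $k$ is finite and $C$ is proper, this is the group occurring in the conjecture of Birch and Swinnerton-Dyer. If $k$ is infinite and finitely generated, the local conditions are much stronger, and one may ask whether they force a torsor to be trivial. Graber, Harris, Mazur and Starr \cite{GHMS} raised this question over $\Q$ in the following form: if a pencil of curves of genus one has no section, is there a member, defined over a finite extension of the ground field, which has no point over that extension? The group $\Sha_C(A)$ was later studied by Sa\"{\i}di and Tamagawa \cite{ST}. Even its finiteness has remained open for general $A$. We settle both questions in positive characteristic.

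\begin{thm}[Thm.~\ref{main}]\label{thmA}
Let $k$ be an infinite finitely generated field of characteristic $p>0$ and $C$ a smooth $k$-variety of positive dimension, with function field $K$. Let $E$ be a torsor under an abelian variety $A/K$, and $\cE$ a smooth proper model of $E$ over a dense open of $C$. If $E(K)=\emptyset$, then the closed points $c$ such that $\cE_c(k(c))=\emptyset$ are dense in $C$. In particular, if $C$ is a curve, then
$$\Sha_C(A)=0.$$
\end{thm}

No assumption is made on $p$, on the order of $E$ or on the reduction of $A$. The case $\dim A=\dim C=1$ answers the question of \cite{GHMS} affirmatively over global function fields.

Thm.~\ref{thmA} is deduced from our second main result, a theorem of Noether--Lefschetz type for Mordell--Weil groups over finite fields.

\begin{thm}[Thm.~\ref{spec}]\label{thmB}
Let $K$ be the function field of a variety of dimension at least $2$ over a finite field, and $A$ an abelian variety over $K$. There is an abelian variety $B/K$, product of pairwise non-isogenous simple ones, with the following property. For every $n\ge 1$, a model of $B$ contains a curve $D$, defined over a finite field $F$, such that the specialization map
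$$A(K(B))=A(K)\oplus\Hom(B,A)\longrightarrow A(F(D))$$
has finite kernel and cokernel, both of order prime to $n$.
\end{thm}

For example, an elliptic curve of rank $r$ over $K$ with $\End=\mathbb Z$ has specializations over global fields whose rank is $r$ or $r+1$.

\para The earlier finiteness theorems for $\Sha_C(A)$ concern isotrivial abelian varieties. Sa\"{\i}di and Tamagawa prove that the prime-to-$p$ part is finite in that case (\cite{ST} Thm.~4.1). Harari and Szamuely \cite{HS} treat constant commutative groups in characteristic zero. Very recently Zhang \cite{Zh} obtained finiteness, including the $p$-part, for constant semi-abelian varieties, when $k$ is a global function field and $C$ is proper with a zero-cycle of degree prime to $p$. For abelian varieties in characteristic $p$, Thm.~\ref{thmA} removes all these hypotheses and replaces finiteness by vanishing.

Specializations preserving the rank are known to exist when the ground field is large enough. See \cite{GS} for uncountable fields of characteristic zero. Over infinite finitely generated fields of characteristic $p$, Ambrosi \cite{Am} proved that Galois generic points preserve the N\'eron--Severi rank, and Keller \cite{Kel} deduced a statement for Mordell--Weil groups. Our curves have to be defined over finite fields, and this creates two difficulties.

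The first is that a family over a finite field with infinite geometric monodromy has no Galois generic closed point. We ask for less, namely that Frobenius have no eigenvalue $1$ on the part of the cohomology which moves in the family. This is enough to apply Morrow's variational Tate theorem in crystalline cohomology \cite{Mo}. The passage from $\ell$-adic to crystalline cohomology follows Ambrosi's method. The monodromy is computed by Katz's method of moments \cite{Ka}, with the theorem of Guralnick and Tiep \cite{GT}, which depends on the classification of finite simple groups.

The second is that the sign of the functional equation may force the eigenvalue $1$ on every member of the family. We use two devices against this. A degeneration to a reducible curve makes the total multiplicity of the eigenvalue $1$ even. Replacing $K$ by $K(B)$ makes its multiplicity on the fixed part even as well, and does not affect the triviality of torsors. In one case the latter step relies on the rigid cohomology of the Dieudonn\'e crystal of $A$.

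\para The text is arranged as follows.

\ref{secgroups}. \emph{Preliminaries part I: monodromy groups}. We fix conventions and determine when a coset of a classical group contains an element without fixed vector.

\ref{seccrys}. \emph{Preliminaries part II: deformation of divisors}. We give a criterion, in terms of $\ell$-adic Frobenius eigenvalues, for all divisor classes on a closed fiber to come from the geometric generic fiber.

\ref{seccurves}. \emph{Complete intersection curves}. We compute the monodromy of a family of curves with arbitrary pure coefficients. Under a parity assumption, we find members on which the moving part has no eigenvalue $1$ (Prop.~\ref{noone}).

\ref{secparity}. \emph{Adjusting the parity}. We construct $B$ so that this assumption holds.

\ref{secmain}. \emph{The local-global theorem}. We prove Thm.~\ref{thmB} and then Thm.~\ref{thmA}.

\para The method needs finite residue fields and says nothing about the original question over number fields. We do not treat semi-abelian varieties either.

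\section{Preliminaries part I: monodromy groups}\label{secgroups}

\para \emph{Conventions.} Varieties are integral. If $Y$ is defined over $\Fq$, then $\bar Y$ is its base change to $\overline{\mathbb F}_q$. We fix a prime $\ell\ne p$ and an isomorphism $\Ql\simeq\mathbb C$, which is used to define weights. A \emph{sheaf} is a lisse $\Ql$-sheaf unless otherwise stated, and $\cF^{\geom}$ is the subsheaf of geometric invariants of $\cF$. Frobenius elements $\Fr$ are geometric. For an abelian variety $A$ we put $V(A)=T_\ell A\otimes\Ql$, which is pure of weight $-1$. Finally, $\mu(g,W)$ denotes the multiplicity of $1$ as a root of the characteristic polynomial of $g$ on $W$.

The following results of \cite{De} are used freely. Let $\cF$ be pure of weight $w$ on a smooth geometrically connected variety $Y$ of dimension $n$. Then $H^i_c(\bar Y,\cF)$ has weights $\le w+i$. The sheaf $\cF$ is geometrically semisimple, so that $H^{2n}_c(\bar Y,\cF)=\cF^{\geom}(-n)$. The identity component of its geometric monodromy group is semisimple.

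We also use Nishimura's lemma: a proper scheme over a regular local ring which has a point over the fraction field has one over the residue field.

\begin{thm}[\cite{GT} Thm.~1.4]\label{GT}
Let $W$ be a complex vector space of dimension $>6$, let $\mathcal G$ be $GL(W)$, $O(W)$ or $Sp(W)$, and let $G\subset\mathcal G$ be a closed reductive subgroup. If $G$ and $\mathcal G$ have the same invariants in $W^{\otimes4}\otimes (W^\vee)^{\otimes4}$, then $G$ contains the derived group of $\mathcal G$.
\end{thm}

For $\dim W\ge 8$, these invariants have dimension $24$ for $GL(W)$ and $105$ for $O(W)$ and $Sp(W)$.

\para The next lemma is stated so as to cover sheaves which are irreducible without being geometrically irreducible.

\begin{lem}\label{coset}
Let $W=\bigoplus_{i\in\mathbb Z/e}W_i$ be a $\Ql$-vector space, with $\dim W_i=w\ge3$. Let $\varphi\in GL(W)$ satisfy $\varphi W_i=W_{i+n}$, with $n$ prime to $e$. Let $H_0\subset GL(W)$ be a subgroup preserving each $W_i$, of one of the following two kinds.
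\begin{enumerate}[(a)]
\item $H_0$ acts on $W_0$ as $SL$, $SO$ or $Sp$, acts trivially on the other $W_i$, and is normalized by $\varphi^e$.
\item $e=2r$, the group $H_0$ acts on $W_0$ as $SL$, on $W_r$ by the dual representation and trivially on the other $W_i$, and it is normalized by $\varphi^r$.
\end{enumerate}
If $\mu(\varphi,W)$ is even, then $\mu(h\varphi,W)=0$ for some $h\in H_0$.
\end{lem}

\begin{proof}
If $P(X)$ is the characteristic polynomial of $(h\varphi)^e$ on $W_0$, that of $h\varphi$ on $W$ is $P(X^e)$. Hence $\mu(h\varphi,W)=\mu((h\varphi)^e,W_0)$.

(a) On $W_0$ we have $(h\varphi)^e=h\psi$, where $\psi=\varphi^e|_{W_0}$. For $SL$, the coset $H_0\psi$ consists of all matrices with a given determinant, and the assertion is clear. In the other cases $\psi=\lambda\gamma$, with $\lambda$ a scalar and $\gamma$ an isometry of the invariant form. The coset contains elements whose eigenvalues are pairs $\lambda t_j^{\pm1}$, with arbitrary $t_j$, together with the following ones in the orthogonal case: $\lambda\det\gamma$ if $w$ is odd, and $\pm\lambda$ if $w$ is even and $\det\gamma=-1$. So it contains an element $\psi'$ with $\mu(\psi')\le1$, and equality is only possible in the orthogonal case with $\lambda=\pm1$. In that case $\psi$ and $\psi'$ are isometries with the same determinant. An isometry $g$ satisfies $(-1)^{\mu(g)}=\det(-g)$. Thus $\mu(\psi')$ is even, hence zero.

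(b) On $W_0\oplus W_r$ we have $\theta:=(h\varphi)^r=h\varphi^r$, and $\theta$ exchanges the two summands. The invariant pairing $\langle\ ,\ \rangle:W_0\times W_r\to\Ql$ is unique up to a scalar. Hence there is a constant $c$, independent of $h$, such that $\langle\theta y,\theta x\rangle=c\langle x,y\rangle$. The bilinear form $\beta(x,x')=\langle x,\theta x'\rangle$ on $W_0$ then satisfies $\beta(\theta^2x,x')=c\,\beta(x',x)$. In matrix terms,
$$P(X)=\det(X\beta-c\,\beta^t)/\det\beta .$$
As $h$ varies, $\beta$ runs through all nondegenerate forms up to scalars. If $c\ne1$, take $\beta$ symmetric. If $c=1$ and $w$ is even, take $\beta$ alternating. In both cases $P(1)\ne0$. If $c=1$ and $w$ is odd, then $X^wP(1/X)=-P(X)$, so that $1$ is a root of odd multiplicity for every $h$. For $h=1$ this contradicts the hypothesis.
\end{proof}

\section{Preliminaries part II: deformation of divisors}\label{seccrys}

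\para\label{facts} Let $f:\cX\to T$ be a smooth projective morphism of smooth varieties over a finite field. Denote by $R^if_{\rm crys*}$ the convergent $F$-isocrystal whose fibers are the rational crystalline cohomology groups of the fibers of $f$. We need the following results.

\begin{enumerate}
\item (\cite{Mo} Thm.~1.4.) Let $t$ be a closed point and $z\in\Pic(\cX_t)_\Q$. If the crystalline Chern class of $z$ extends to a horizontal section of $R^2f_{\rm crys*}$, then it is the restriction of the Chern class of an element of $\Pic(\cX)_\Q$.
\item The $F$-isocrystal $R^if_{\rm crys*}$ is overconvergent (\cite{La}, \cite{Am}). The functor from overconvergent to convergent $F$-isocrystals is fully faithful \cite{Ke1}.
\item At each closed point, Frobenius has the same characteristic polynomial on $R^if_{\rm crys*}$ and on $R^if_*\Q_\ell$ \cite{KM}.
\item Rigid cohomology with coefficients in an overconvergent $F$-isocrystal is finite dimensional and satisfies Poincar\'e duality \cite{Ke2} and the trace formula \cite{ES}. If the coefficients are pure of weight $w$, then $H^i_c$ has weights $\le w+i$ \cite{Ke3}.
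\end{enumerate}

\para Assume now that $T$ is geometrically connected, with generic point $\eta$, and that the fibers of $f$ are geometrically connected surfaces. Put $\Lambda=\NS(\cX_{\bar\eta})_\Q$. The group $\pi_1(T)$ acts on $\Lambda$ through a finite quotient, and specialization embeds $\Lambda$ in $\NS(\cX_{\bar t})_\Q$ for every $t$. The intersection form is nondegenerate on $\Lambda$, so that
$$R^2f_*\Ql(1)=(\Lambda\otimes\Ql)\oplus\cW,$$
where $\cW$ is the orthogonal complement of $\Lambda$.

Every $\pi_1(T)$-invariant element of $\Lambda$ comes from $\Pic(\cX)_\Q$. Indeed, it suffices to take the norm of a line bundle defined over a finite normal extension of the function field of $T$, and to extend it to the regular scheme $\cX$.

\begin{prop}\label{deform}
Let $t$ be a closed point of $T$ such that $\mu(\Fr_t,\cW/\cW^{\geom})=0$. Then the class of every element of $\Pic(\cX_t)_\Q$ lies in $\Lambda$.
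\end{prop}

\begin{proof}
After extending the ground field we may assume that $t$ is rational. Let $T'\to T$ be a connected finite \'etale Galois cover which trivializes $\Lambda$. The elements of $\Lambda$ come from $\Pic(\cX_{T'})_\Q$. Their Chern classes span a sub-$F$-isocrystal of $R^2f_{\rm crys*}(1)$ over $T'$, which descends to $T$ and on which the cup product is nondegenerate. Let $\cM$ be its orthogonal complement. It is a direct factor, hence is overconvergent by Sect.~\ref{facts} (ii). By (iii), $\cM$ and $\cW$ have the same Frobenius polynomials at all closed points.

Let $n=\dim T$. The duals $\cM^\vee$ and $\cW^\vee$ are pure of weight $0$ and have the same $L$-function. In both theories, $H^{2n}_c$ is pure of weight $2n$ by duality, and the other $H^i_c$ have smaller weights. The common $L$-function therefore determines the Frobenius polynomial of $H^{2n}_c$. By duality again, Frobenius has the same characteristic polynomial on $H^0_{\rm rig}(T,\cM)$ and on $\cW^{\geom}$. As $H^0_{\rm rig}(T,\cM)$ injects into the fiber $\cM_t$, we get
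$$\mu\big(\Fr_t,\ \cM_t/H^0_{\rm rig}(T,\cM)\big)=0 .$$

Let $z$ be the class of an element of $\Pic(\cX_t)_\Q$. Write $z=z_1+z_2$ in $\NS(\cX_{\bar t})_\Q$, with $z_1\in\Lambda$ and $z_2$ orthogonal to $\Lambda$. Both terms are Galois invariant, so $z_2$ comes from $\Pic(\cX_t)_\Q$. Its crystalline class lies in $\cM_t$ and is fixed by $\Fr_t$. It therefore belongs to $H^0_{\rm rig}(T,\cM)$. By Sect.~\ref{facts} (i) we get $z_2\in\Lambda$, whence $z_2=0$.
\end{proof}

\section{Complete intersection curves}\label{seccurves}

\subsection{The family} In this section $Y$ is a smooth geometrically connected closed subvariety of $\mathbb A^\nu_{\Fq}$, of dimension $m+1\ge2$, with function field $L$. Put $d=800$ (any larger value would do), and let $P_d$ be the affine space of polynomials of degree $\le d$ on $\mathbb A^\nu$. We consider
$$\bP=P_{2d}\times P_d^{m-1},\qquad \cD=\{(y,f)\in Y\times\bP:\ f(y)=0\},\qquad \pi:\cD\to\bP .$$
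The variety $\cD$ is a vector bundle over $Y$. The fiber of $\pi$ at $f$ is denoted by $D_f$. If $t$ is a closed point of $\bP$, we write $F_t$ for its residue field and $L_t$ for the function field of $D_t$, when the latter is integral. The \emph{degree} of $t$ is $[F_t:\Fq]$.

\begin{lem}\label{bertini}
\begin{enumerate}
\item Let $Y'\to\bar Y$ be \'etale, with $Y'$ connected. For general $f$, including the geometric generic point of $\bP$, the pullback of $D_f$ to $Y'$ is a smooth connected curve.
\item If $u\in L$ and $du\ne0$, then $du$ has nonzero restriction to the general $D_f$.
\item Let $Z$ be a finite $L$-scheme, extended to a finite scheme over a dense open of $Y$. There are an integer $N$ and a dense open of $\bP$ such that $Z(L)\to Z(L_t)$ is bijective for every closed point $t$ of this open whose degree is prime to $N$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) This is Bertini's theorem (\cite{Jo} Thm.~6.3), applied $m$ times.

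(ii) The pairs $(y,f)$ such that $D_f$ is smooth at $y$ and $du$ is nonzero on its tangent line form a nonempty open of the variety $\cD$, and $\pi$ is dominant.

(iii) After shrinking the open, $Z_{\rm red}$ is a disjoint union of integral schemes, and those with function field $L$ are sections. We must exclude $L_t$-points on any other component. Its function field contains a nontrivial extension $L'/L$ which is either separable or of the form $L(u^{1/p})$ with $du\ne0$. In the second case $u$ is not a $p$-th power in $L_t$, by (ii). If $L'$ is separable with constant field $\Fq$, apply (i). If its constant field is $\mathbb F_{q^c}$ with $c>1$, take $N$ divisible by $c$. Then $L_t$, whose constant field is $F_t$, does not contain $\mathbb F_{q^c}$.
\end{proof}

Let $U$ be a sheaf on $Y$, pure of weight $-1$. We denote by $T$ a dense open of $\bP$, which we shrink freely. We take it so that $\pi$ is smooth over $T$ with geometrically connected fibers, and so that the $R^i\pi_!U$ and $R^i\pi_*U$ are lisse on $T$ and commute with base change, for the finitely many $U$ under consideration. By Lem.~\ref{bertini} (i), the fundamental group of the geometric generic curve maps onto $\pi_1(\bar Y)$. Hence
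\begin{equation}\label{R2}
R^2\pi_!U=U^{\geom}(-1)=H^{2m+2}_c(\bar Y,U)(m)\qquad\text{on }T.
\end{equation}

\begin{defn}
We denote by $\cH(U)$ the image and by $\cK(U)$ the kernel of $R^1\pi_!U\to R^1\pi_*U$ on $T$.
\end{defn}

The stalk of $\cH(U)$ at a geometric point $f$ is $H^1(D_f^c,j_*U)$, where $j:D_f\to D_f^c$ is the smooth compactification. By \cite{De}, the sheaf $\cH(U)$ is pure of weight $0$ and $\cK(U)$ is mixed of weights $\le-1$. Geometric semisimplicity gives a canonical decomposition
$$\cH(U)=\Inv(U)\oplus\Van(U),\qquad \Inv(U)=\cH(U)^{\geom},\qquad \Van(U)^{\geom}=0 .$$
Poincar\'e duality identifies $\cH(U^\vee(1))$ with $\cH(U)^\vee$, compatibly with these decompositions.

\subsection{Moments and monodromy}

\begin{prop}\label{moments}
Let $U,U_1,\dots,U_k$ be sheaves on $Y$, pure of weight $-1$, with $k\le400$.
\begin{enumerate}
\item We have
$$\rk\big(\Van(U_1)\otimes\dots\otimes\Van(U_k)\big)^{\geom}=\sum_{\mathcal P}\ \prod_{\{i,j\}\in\mathcal P}\rk(U_i\otimes U_j)^{\geom},$$
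where $\mathcal P$ runs through the partitions of $\{1,\dots,k\}$ into pairs.
\item The eigenvalues of Frobenius on $\Inv(U)$ are, with multiplicities, its eigenvalues of weight $0$ on $H^{2m+1}_c(\bar Y,U)(m)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $F/\Fq$ be an extension with $Q$ elements. All estimates are for $Q\to\infty$. For $y\in Y(F)$ put $t_U(y)=\tr(\Fr_y,U)=O(Q^{-1/2})$, and for $f\in\bP(F)$ put
$$X_U(f)=\sum_{y\in Y(F)}t_U(y)\big(1_{f(y)=0}-Q^{-m}\big).$$
Let $\mathbf E$ denote the average over $\bP(F)$.

\emph{Step 1}. Polynomials of degree $\le d$ take independent values at any $d+1$ distinct points. So the events $f(y)=0$ have probability $Q^{-m}$, and any $d+1$ of them are independent. For $k\le d$, expand $\mathbf E[X_{U_1}\cdots X_{U_k}]$ as a sum over $(y_1,\dots,y_k)$, and sort the terms according to the partition of $\{1,\dots,k\}$ given by the coincidences among the $y_i$. A block with one element gives a factor $0$. A larger block gives a factor $Q^{-m}(1+O(Q^{-1}))$. Thus a partition with $r$ blocks, none of them a singleton, contributes $O(Q^{r-k/2})$. Up to $O(Q^{-1/2})$ only the partitions into pairs remain, and a pair $\{i,j\}$ contributes $Q^{-m}\sum_yt_{U_i}(y)t_{U_j}(y)$. The trace formula on $Y$ now gives
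\begin{equation}\label{wick}
\mathbf E[X_{U_1}\cdots X_{U_k}]=\sum_{\mathcal P}\prod_{\{i,j\}\in\mathcal P}\tr\big(\Fr_F,(U_i\otimes U_j)^{\geom}(-1)\big)+O(Q^{-1/2}).
\end{equation}
The complex conjugate of $X_U$ is $X_{U^\vee(1)}$. Hence for $k\le400$ the product $X_{U_1}\cdots X_{U_k}$ has bounded mean square. The complement of $T(F)$ has density $O(Q^{-1})$. By the Cauchy--Schwarz inequality, (\ref{wick}) remains true for $k\le400$ if $\mathbf E$ is replaced by the average over $T(F)$.

\emph{Step 2}. Apply the trace formula to $D_f$ and to $Y$. The contributions of $R^2\pi_!U$ and $H^{2m+2}_c(\bar Y,U)$ cancel by (\ref{R2}). Discarding the terms of weight $\le-1$, we find for $f\in T(F)$
$$X_U(f)=-\tr(\Fr_f,\Van(U))+c_U(F)+O(Q^{-1/2}),$$
where
$$c_U(F)=\tr\big(\Fr_F,H^{2m+1}_c(\bar Y,U)(m)\big)-\tr(\Fr_F,\Inv(U)).$$
The average of $X_U$ over $T(F)$ is $O(Q^{-1/2})$ by Step 1. So is that of $\tr(\Fr_f,\Van(U))$, since $\Van(U)^{\geom}=0$. Therefore $c_U(F)=O(Q^{-1/2})$.

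\emph{Step 3}. Two finite families of complex numbers of modulus $1$ coincide if the difference of their $n$-th power sums tends to $0$. Applied to the estimate for $c_U(F)$, this gives (ii). Next, by Step 2 and the trace formula on $T$, the average of $X_{U_1}\cdots X_{U_k}$ over $T(F)$ is
$$(-1)^k\tr\Big(\Fr_F,\big(\textstyle\bigotimes_j\Van(U_j)\big)^{\geom}\Big)+O(Q^{-1/2}).$$
Comparing with (\ref{wick}) gives (i). For odd $k$ both sides of (i) are zero.
\end{proof}

\begin{cor}\label{big}
Let $U$ and $U'$ be geometrically irreducible and pure of weight $-1$. In this statement all isomorphisms are geometric.
\begin{enumerate}
\item The sheaf $\Van(U)$ is geometrically irreducible of rank $\ge9$. The identity component of its geometric monodromy group is $SL$ if $U\not\simeq U^\vee$, and $SO$ or $Sp$ otherwise.
\item If $U'\simeq U^\vee$, then $\Van(U')\simeq\Van(U)^\vee$.
\item If $U'$ is isomorphic neither to $U$ nor to $U^\vee$, then $\End\Van(U)$ and $\End\Van(U')$ have no nontrivial geometric constituent in common.
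\end{enumerate}
\end{cor}

\begin{proof}
The case $k=2$ of Prop.~\ref{moments} (i) gives irreducibility and (ii). It also shows that $\Van(U)$ is self-dual if and only if $U$ is. Let $w$ be the rank of $\Van(U)$. Taking $200$ copies of $U$ and $200$ copies of $U^\vee(1)$ gives $w^{400}\ge200!>8^{400}$. Taking four copies of each gives $105$ invariants if $U$ is self-dual and $24$ otherwise. Thus (i) follows from Thm.~\ref{GT}. In (iii), the sheaf $\End\Van(U)\otimes\End\Van(U')$ has a single geometric invariant, by the case $k=4$.
\end{proof}

\subsection{Degeneration to a reducible curve} This is the place where the first equation is required to have degree $2d$. We use Beilinson's theorem on the singular support (\cite{Be} Thm.~1.3), in the following form. If $\cF$ is a constructible $\mathbb Z/\ell$-sheaf on $\mathbb P^\nu$, there is a closed conical subset $\Sigma\subset T^*\mathbb P^\nu$ of dimension $\le\nu$ with the following property. Let $W\subset\mathbb P^\nu\times\mathbb A^1$ be smooth over $\mathbb A^1$ at a point $(x,0)$. If the conormal space of $W_0\subset\mathbb P^\nu$ at $x$ meets $\Sigma$ only in $0$, then $W\to\mathbb A^1$ is locally acyclic relative to $\cF$ near $(x,0)$. Applying this to the reduction of a lattice, we obtain the same statement for the extension by zero of a sheaf $U$ on $Y$.

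\begin{prop}\label{even}
Consider finitely many sheaves $U$ on $Y$, pure of weight $-1$, and an integer $N\ge1$. There is an element $\varphi\in\pi_1(T)$, whose degree over $\Fq$ is a positive integer prime to $N$, such that all the $\mu(\varphi,\cH(U))$ are even.
\end{prop}

\begin{proof}
Let $\Sigma$ be the union of the sets attached to the sheaves $U$. We view polynomials as homogeneous forms on $\mathbb P^\nu$, and consider the tuples
$$(g_1,g_2,h,f')\in P_d\times P_d\times P_{2d}\times P_d^{m-1}$$
which satisfy the following conditions.
\begin{enumerate}[(a)]
\item For $i=1,2$, the scheme $\{g_i=f'=0\}\subset\mathbb P^\nu$ is smooth of codimension $m$, and its conormal spaces meet $\Sigma$ only in $0$.
\item The scheme $\{g_1=g_2=f'=0\}$ meets the closure of $Y$ transversally, in a finite subset $Z$ of $Y$ on which $h$ does not vanish.
\item The line $\tau\mapsto(g_1g_2+\tau h,f')$ of $\bP$ meets $T$.
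\end{enumerate}
They hold on a dense open $\Omega$. This is clear for (b) and (c). For (a), note that the projectivization of $\Sigma$ has dimension $\le\nu-1$, while being conormal to a given nonzero covector imposes $m+(\nu-m)=\nu$ conditions.

Let $F/\Fq$ be an extension of large degree prime to $N$. To $(g,f')$ defined over $F$ attach the vector formed by the parities of the integers
$$\mu\big(\Fr_F,H^1_c(\bar Y\cap\{g=f'=0\},U)\big).$$
If there are $a$ sheaves, then for each $f'$ a proportion at least $2^{-a}$ of the pairs $(g_1,g_2)$ give the same vector. Hence this happens for some point of $\Omega(F)$, which we now fix.

Consider the family $W=\{g_1g_2+\tau h=f'=0\}\subset\mathbb P^\nu\times\mathbb A^1$. Let $\xi$ be the generic point of the henselization of $\mathbb A^1_F$ at $0$. By (c) it maps to $T$. We let $\varphi$ be the image in $\pi_1(T)$ of a lift of $\Fr_F$ to $\mathrm{Gal}(\bar\xi/\xi)$.

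The curve $Y\cap W_0$ is the union of two smooth curves $D_1$ and $D_2$, which cross at $Z$. By (a) and (b), the vanishing cycles of the extension by zero of $U$ are supported on $Z$. At a point $x\in Z$, the family $Y\cap W$ has the local equation $uv=\tau$ and $U$ is lisse. So the vanishing cycles at $x$ lie in degree $1$ and are isomorphic to $U_x(-1)$, which has weight $1$. Since $W$ is proper over $\mathbb A^1$, we get exact sequences of geometric cohomology groups
\begin{gather*}
0\to H^1_c(D_1\cup D_2,U)\to H^1_c(D_{\bar\xi},U)\to\bigoplus_{x\in Z}U_x(-1),\\
\bigoplus_{x\in Z}U_x\to H^1_c(D_1\cup D_2,U)\to H^1_c(D_1,U)\oplus H^1_c(D_2,U)\to0 .
\end{gather*}
By the choice of $g_1$ and $g_2$, it follows that $\mu(\varphi,R^1\pi_!U)$ is even.

It remains to see that $\mu(\varphi,\cK(U))=0$. The first sequence shows that inertia at $\xi$ acts trivially on the generalized eigenspaces of $\varphi$ of weight $0$ in $R^1\pi_!U$. So the logarithm of monodromy $\mathsf N$ kills the weight $0$ part of any subquotient. Consider a pure subquotient of $\cK(U)$, of weight $-i\le-1$. By \cite{De} 1.8.4, its weight $0$ part at $\xi$ is the graded piece $\mathrm{gr}_i$ of the monodromy filtration, on which $\mathsf N^i$ is injective. This part is therefore zero.
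\end{proof}

\subsection{Curves without the eigenvalue $1$}

\begin{prop}\label{noone}
Consider finitely many irreducible sheaves $U$ on $Y$, pure of weight $-1$, such that all the $\mu(\Fr_{\Fq},\Inv(U))$ are even. For every $N\ge1$, every dense open of $T$ contains a closed point $t$ of degree prime to $N$ such that all the $\mu(\Fr_t,\Van(U))$ vanish.
\end{prop}

\begin{proof}
Each $U$ is induced from a geometrically irreducible sheaf over some $\mathbb F_{q^e}$. Its geometric constituents $U_i$, $i\in\mathbb Z/e$, are pairwise non-isomorphic and are permuted cyclically by Frobenius. We enlarge $N$ so that it is divisible by each $e$, and by the order of each root of unity which is an eigenvalue of Frobenius on some $\Inv(U)$. Let $\varphi$ be given by Prop.~\ref{even}, and let $n$ be its degree. Then $\mu(\varphi,\Inv(U))=\mu(\Fr_{\Fq},\Inv(U))$, so that $\mu(\varphi,\Van(U))$ is even.

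Let $G$ be the geometric monodromy group of $\bigoplus_U\Van(U)$, and let $H$ be its identity component. Fix $U$ and put $W_i=\Van(U_i)$. With a suitable indexing we have $\varphi W_i=W_{i+n}$. By Cor.~\ref{big} (i), applied over $\mathbb F_{q^e}$, exactly one simple ideal $\mathfrak a_i$ of the semisimple Lie algebra of $H$ acts nontrivially on $W_i$. It is normalized by $G$, and $\varphi\mathfrak a_i\varphi^{-1}=\mathfrak a_{i+n}$. Let $H_0\subset H$ be the connected subgroup with Lie algebra $\mathfrak a_0$.

If $\mathfrak a_i\ne\mathfrak a_0$ for all $i\ne0$, we are in case (a) of Lem.~\ref{coset}. Assume that $\mathfrak a_r=\mathfrak a_0$ for some $0<r<e$. Then $\mathfrak a_0$ is a nontrivial common $G$-constituent of $\End W_0$ and $\End W_r$, so $U_r\simeq U_0^\vee$ geometrically by Cor.~\ref{big} (iii). Thus $r$ is unique and $U_0$ is not self-dual. Applying a power of Frobenius gives $U_{2r}\simeq U_r^\vee\simeq U_0$, whence $e=2r$. By Cor.~\ref{big} (i), (ii), we are in case (b).

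In both cases, the condition $\mu(h\varphi,\Van(U))=0$ defines a nonempty open subset of $H$. As $H$ is irreducible, some $h$ satisfies it for all $U$ at once. Since $\pi_1(\bar T)$ is Zariski dense in $G$, there is also an element $g\in\pi_1(\bar T)$ such that all the $\mu(g\varphi,\Van(U))$ vanish. The elements of $\pi_1(T)$ which have no eigenvalue $1$ on the $\Van(U)$, and whose degree is invertible modulo $N$, thus form a nonempty open subset, stable under conjugation. We conclude by Chebotarev's theorem.
\end{proof}

\section{Adjusting the parity}\label{secparity}

\para We first express the assumption of Prop.~\ref{noone} in terms of $L$-functions.

\begin{defn}
If $U$ is pure of weight $-1$ on a smooth geometrically connected $\Fq$-variety $Y$ of dimension $m+1$, we denote by $\rho(Y,U)$ the order of vanishing of $L(Y,U,X)$ at $X=q^{-m}$.
\end{defn}

For weight reasons, the eigenvalue $q^m$ can only occur in $H_c^{2m+1}(\bar Y,U)$, and it does not occur in the cohomology of a proper closed subset of $Y$. So $\rho(Y,U)$ is unchanged when $Y$ is replaced by a dense open. In the situation of Sect.~\ref{seccurves}, Prop.~\ref{moments} (ii) gives
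\begin{equation}\label{rho}
\rho(Y,U)=\mu(\Fr_{\Fq},\Inv(U)).
\end{equation}

\para Let $S$ be a smooth geometrically connected $\Fq$-variety of dimension $s\ge2$, with function field $K$. We shrink $S$ so that the abelian varieties under consideration extend to abelian schemes. By the theorem of Zarhin and Mori \cite{Za}, Tate modules of abelian varieties over $K$ are semisimple, and $\Hom(A,A')\otimes\Ql=\Hom_{\pi_1(S)}(V(A),V(A'))$.

Let $A$ be simple over $K$. Let $\Delta=\End(A)_\Q$, let $Z$ be its center, and write $[\Delta:Z]=\delta^2$. Then
$$V(A)=\bigoplus_{\sigma:Z\to\Ql}U_\sigma^{\oplus\delta},$$
where the $U_\sigma$ are irreducible and pairwise non-isomorphic. Non-isogenous simple abelian varieties have no constituent in common.

\begin{lem}\label{index}
\begin{enumerate}
\item The integer $\rho=\rho(S,U_\sigma)$ does not depend on $\sigma$.
\item If $\delta$ is even, then $\rho$ is even.
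\end{enumerate}
\end{lem}

\begin{proof}
(i) For a prime $v\ne p$, let $M_v$ be the dual of the rational $v$-adic Tate module of $A$. Let $M_p$ be the Dieudonn\'e crystal of $A$ up to isogeny, that is $R^1f_{\rm crys*}$ for the abelian scheme $f$ extending $A$. It is overconvergent by Sect.~\ref{facts} (ii). The algebra $\Delta\otimes\Q_v$ acts on the right on $M_v$ in all cases.

The trace of an endomorphism of a closed fiber on $M_v$ is rational and independent of $v$. Apply this to the products of elements of $Z$ with powers of the Frobenius endomorphism. We find a power series $L_Z(X)\in Z[[X]]$ such that, for every $v$ and every $\sigma:Z\to\overline\Q_v$, the $L$-function of the $\sigma$-component of $M_v$ is $\sigma(L_Z)$. It is a rational function. A polarization identifies $M_\ell\otimes\Ql$ with $V(A)(-1)$. Hence the $\sigma(L_Z)$ for $v=\ell$ are, in some order, the functions $L(S,U_\sigma,qX)^\delta$. They all have the same order at the rational point $X=q^{-s}$. This proves (i), and shows that this order is $\delta\rho$.

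(ii) \emph{Case 1. There is a finite place $w$ of $Z$ at which the index $j$ of $\Delta_w$ is even.} Let $v$ be the prime below $w$, and let $M_w$ be the corresponding direct factor of $M_v$. Its $L$-function has order $\delta\rho[Z_w:\Q_v]$ at $q^{-s}$. By the trace formula, this order is an alternating sum of the dimensions of the generalized eigenspaces $E^i$, for the eigenvalue $q^s$, in the compactly supported cohomology of $M_w$. The $\Q_v$-dimension of any $\Delta_w$-module of finite type is divisible by $\delta j[Z_w:\Q_v]$. If $v\ne p$, each $E^i$ is such a module, and we conclude that $j$ divides $\rho$.

Suppose that $v=p$, and write $q=p^a$. Now $E^i$ is a vector space over $W(\Fq)[1/p]$, with a semilinear Frobenius $\phi$ commuting with $\Delta_w$. The operator $u=(p^{-s}\phi)^a$ is linear and unipotent. Its unipotent $a$-th root $u^{1/a}$ is a polynomial in $u$ with rational coefficients. So $p^{-s}\phi\,u^{-1/a}$ is semilinear, commutes with $\Delta_w$, and has trivial $a$-th power. By Galois descent its fixed vectors form a $\Q_p$-structure on $E^i$, which is a $\Delta_w$-module. We conclude as before.

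\emph{Case 2. All the indices at finite places are odd.} Since $\delta$ is the least common multiple of the local indices, $\Delta$ is ramified at a real place. By Albert's classification (\cite{Mu} \S21), $\Delta$ is a totally definite quaternion algebra over a totally real field, and the Rosati involution is the standard involution. The Weil pairing on $U_\sigma\otimes\Ql^2$ is then the tensor product of an alternating form on $\Ql^2$ with a perfect symmetric pairing $U_\sigma\otimes U_\sigma\to\Ql(1)$. Apply Sect.~\ref{seccurves} to an affine open of $S$. The cup product is a perfect alternating pairing on $\cH(U_\sigma)$, hence on $\Inv(U_\sigma)$, and Frobenius preserves it. So $\rho$ is even by (\ref{rho}).
\end{proof}

\begin{prop}\label{adjust}
Let $J$ be an abelian variety over $K$. There is a product $B$ of pairwise non-isogenous simple isogeny factors of $J$ such that, if $\cB\to S$ is the abelian scheme extending $B$, then $\rho(\cB,U)$ is even for every irreducible constituent $U$ of $V(J)$.
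\end{prop}

\begin{proof}
Let $f:\cB\to S$ be any abelian scheme, of relative dimension $g$, with generic fiber $B$. We claim that
\begin{equation}\label{shift}
\rho(\cB,U)=\rho(S,U)+\dim\Hom_{\pi_1(S)}(U,V(B)).
\end{equation}
Indeed, $L(\cB,U,X)$ is computed by the groups $H^a_c(\bar S,U\otimes R^if_*\Ql)$, which have weights $\le a+i-1$. The eigenvalue $q^{s+g-1}$ can only occur for $(a,i)=(2s-1,2g)$ and $(a,i)=(2s,2g-1)$, and both have odd total degree. The first group contributes $\rho(S,U)$. As $R^{2g-1}f_*\Ql=V(B)(-g)$, the second contributes the multiplicity of the eigenvalue $1$ on $(U\otimes V(B))^{\geom}(-1)$. By semisimplicity and $V(B)^\vee(1)\simeq V(B)$, this is the last term of (\ref{shift}).

Let $A_1,A_2,\dots$ represent the isogeny classes of simple factors of $J$. Let $\delta_i$ and $\rho_i$ be the integers attached to $A_i$ in Lem.~\ref{index}. Take for $B$ the product of the $A_i$ such that $\rho_i$ is odd. For these, $\delta_i$ is odd by Lem.~\ref{index} (ii). If $U$ is a constituent of $V(A_i)$, then (\ref{shift}) equals $\rho_i$ when $\rho_i$ is even, and $\rho_i+\delta_i$ when $\rho_i$ is odd.
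\end{proof}

\section{The local-global theorem}\label{secmain}

\subsection{Specialization of Mordell--Weil groups}\label{setup}

Keep $S$ and $K$ as in Sect.~\ref{secparity}, and let $A$ be any abelian variety over $K$. Since $K$ is infinite, $A$ is an isogeny factor of the Jacobian $J$ of a smooth projective geometrically connected curve $X/K$ (\cite{Mi} Thm.~10.1). We shrink $S$ so that $X$ extends to a smooth projective family.

Let $B$ be given by Prop.~\ref{adjust}, and let $Y$ be a dense affine open of $\cB$. Its function field is $L=K(B)$. We use the notations of Sect.~\ref{seccurves} for this $Y$. The map $\pi_1(Y)\to\pi_1(S)$ is surjective, so the constituents of $V(J)$ remain irreducible on $Y$. By (\ref{rho}) they satisfy the assumption of Prop.~\ref{noone}. Every $L$-point of $A$ or $J$ extends over $Y$, by Weil's extension theorem, and can thus be restricted to the curves $D_t$.

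\begin{prop}\label{rank}
For every $N\ge1$, every dense open of $T$ contains a closed point $t$ of degree prime to $N$ such that $A(L)_\Q\to A(L_t)_\Q$ is surjective.
\end{prop}

\begin{proof}
It suffices to treat the case $A=J$.

\emph{Step 1. A family of surfaces.} Work first over the perfect closure of the function field of $T$. The generic curve $D_\eta$ has a smooth compactification $D_\eta^c$. By resolution of singularities of surfaces, the pullback of $X$ to $D_\eta$ has a smooth projective compactification which maps to $D_\eta^c$. After shrinking $T$, all this spreads out over a smooth finite radicial cover $T_1$ of $T$. We obtain a smooth projective family of surfaces $\cX\to T_1$, fibered over a family of smooth projective curves, and extending the pullback of $X$ to $\cD_{T_1}$. We identify the fundamental groups of $T_1$ and $T$, as well as their closed points and the residue fields of the latter.

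Let $\Lambda$ and $\cW$ be as in Sect.~\ref{seccrys}. Let $\Lambda_1\subset\Lambda$ be spanned by an ample class defined over $T_1$ and by the components of the fibers of $\cX_{\bar\eta}\to D^c_{\bar\eta}$. By the Hodge index theorem, $\Lambda=\Lambda_1\oplus\Lambda_0$, where $\Lambda_0$ is the orthogonal complement of $\Lambda_1$. The Leray spectral sequence of this fibration identifies the orthogonal complement of $\Lambda_1$ in $H^2(\cX_{\bar\eta},\Ql(1))$ with $H^1(D^c_{\bar\eta},j_*V(J))$. Therefore
$$\cH(V(J))=(\Lambda_0\otimes\Ql)\oplus\cW .$$
The monodromy of $\Lambda_0$ is finite. By Cor.~\ref{big} (i), no nonzero subsheaf of $\Van(V(J))$ has finite monodromy. Hence $\Lambda_0\subset\Inv(V(J))$ and
$$\cW/\cW^{\geom}\simeq\Van(V(J)).$$
In particular $\pi_1(T)$ acts on $\Lambda_0$ through $\mathrm{Gal}(\mathbb F_{q^c}/\Fq)$ for some $c$. We may assume that $c$ divides $N$.

\emph{Step 2. Deformation of a point.} Choose $t$ as in Prop.~\ref{noone}. Prop.~\ref{deform} applies at $t$. Moreover, as the degree of $t$ is prime to $c$, every element of $\Lambda_0$ fixed by $\Fr_t$ is fixed by $\pi_1(T)$.

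Let $P\in J(L_t)$. A positive multiple of $P$ is represented by a divisor of degree $0$ on $X_{L_t}$. Let $z$ be the class of its closure in $\cX_t$. By Prop.~\ref{deform} we can write $z=z_1+z_0$ with $z_i\in\Lambda_i$, and both terms are fixed by $\Fr_t$. The classes $z$ and $z_0$ have degree $0$ on the fibers of $\cX_t\to D_t^c$. Hence so does $z_1$, which is therefore the class of a vertical $\Q$-divisor on $\cX_{\bar t}$.

The class $z_0$ is fixed by $\pi_1(T)$, so it comes from some $\cL\in\Pic(\cX)_\Q$. A multiple of $\cL$ defines a section $P'$ of the Jacobian scheme over $\cD_{T_1}$. Numerically trivial line bundles on $\cX_{\bar t}$ are torsion, because the ground field is $\overline{\mathbb F}_q$. It follows that the restriction of $P'$ to $D_t$ is a nonzero rational multiple of $P$ in $J(L_t)_\Q$.

Finally, the function field of $\cD_{T_1}$ is a finite purely inseparable extension of a purely transcendental extension of $L$. Neither kind of extension changes $J(L)_\Q$. So a multiple of $P'$ comes from $J(L)$.
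\end{proof}

The passage from ranks to torsors is a variant of the usual proof of N\'eron's specialization theorem, with Lem.~\ref{bertini} (iii) in the role of Hilbert irreducibility. Compare \cite{ST}.

\begin{thm}\label{spec}
Let $n\ge1$, let $b\in K$ be non-constant, and consider finitely many $A$-torsors $E$ over $K$ without $K$-points, with chosen models over dense opens of $S$. Every dense open of $T$ contains a closed point $t$ with the following properties.
\begin{enumerate}
\item The map $A(L)\to A(L_t)$ has finite kernel and cokernel, of order prime to $n$.
\item Each $E$ specializes to a torsor over $L_t$ which has no $L_t$-point.
\item The function $b$ is defined and non-constant on $D_t$.
\end{enumerate}
\end{thm}

\begin{proof}
Write $b=u^{p^j}$ in $L$, with $du\ne0$. Then (iii) holds on a dense open of $T$ by Lem.~\ref{bertini} (ii).

We may assume that $n\ge2$ and that $n$ kills the classes of the torsors $E$. Since $B$ is smooth and has a $K$-point, Nishimura's lemma shows that $E(L)=\emptyset$. Consider the Kummer sequence in flat cohomology
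$$0\to A(L)/n\xrightarrow{\ \partial\ }H^1(L,A[n])\to H^1(L,A)[n]\to0,$$
and lift the class of $E$ to an element $\epsilon_E$ of the middle group. The groups $A(L)$ and $A(L_t)$ are finitely generated, by the Lang--N\'eron theorem. So the $A[n]$-torsors
$$\partial a\quad\text{and}\quad\epsilon_E-\partial a\qquad(a\in A(L)/n)$$
are finite in number. They are finite $L$-schemes, and the only one with an $L$-point is $\partial0=A[n]$. Apply Lem.~\ref{bertini} (iii) to all of them, and then Prop.~\ref{rank}. We obtain a point $t$ such that:
\begin{itemize}
\item[--] the map $A(L)[n]\to A(L_t)[n]$ is bijective;
\item[--] the map $A(L)/n\to A(L_t)/n$ is injective;
\item[--] none of the torsors $\epsilon_E-\partial a$ has an $L_t$-point;
\item[--] $\rk A(L_t)\le\rk A(L)$.
\end{itemize}
A finitely generated abelian group $M$ satisfies $|M/n|=n^{\rk M}|M[n]|$. Hence the ranks are equal and $A(L)/n\to A(L_t)/n$ is bijective. Together with the first property, this gives (i).

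If $E$ had an $L_t$-point, the specialization of $\epsilon_E$ would be $\partial a'$ for some $a'\in A(L_t)/n$. The element $a'$ comes from some $a\in A(L)/n$. Then $\epsilon_E-\partial a$ would have an $L_t$-point, which is excluded. This proves (ii).
\end{proof}

A rational map from $B$ to $A$ is a homomorphism followed by a translation, so that $A(L)=A(K)\oplus\Hom(B,A)$. Thus Thm.~\ref{thmB} follows from (i).

\subsection{Torsors over a finitely generated field} It remains to lift the curve $D_t$ to a closed point of $C$.

\begin{thm}\label{main}
Let $k$, $C$, $K$, $A$, $E$ and $\cE$ be as in Thm.~\ref{thmA}, with $E(K)=\emptyset$. Every dense open of $C$ contains a closed point $c$ such that $\cE_c(k(c))=\emptyset$. If $C$ is a curve, then $\Sha_C(A)=0$.
\end{thm}

\begin{proof}
Choose a smooth affine $\mathbb F_p$-variety $S_0$ with function field $k$. It has positive dimension, since $k$ is infinite. Choose a smooth morphism of varieties $S\to S_0$ whose generic fiber is a dense open of the given open of $C$. We shrink $S$ so that $\cE$ extends to a smooth proper $S$-scheme, and so that the conventions of Sect.~\ref{setup} are met. The variety $S$ has dimension $\ge2$, and it is geometrically connected over the algebraic closure $\Fq$ of $\mathbb F_p$ in $K$.

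Apply Thm.~\ref{spec} to $E$ and to a non-constant function $b$ on $S_0$. Let $x\in S$ be the image of the generic point of $D_t$, and let $x_0\in S_0$ be the image of $x$. Then $\cE$ has no point over the residue field $\kappa(x)\subset L_t$. By Thm.~\ref{spec} (iii), both $\kappa(x_0)$ and $\kappa(x)$ have transcendence degree $1$ over $\mathbb F_p$. So $x$ is closed in its fiber, whose local ring at $x$ is regular of dimension $r=\dim C$.

Lift a regular system of parameters of this ring to elements $u_1,\dots,u_r$ of $\cO_{S,x}$, and put
$$R=\cO_{S,x}/(u_1,\dots,u_r).$$
The local ring $R$ is flat over $\cO_{S_0,x_0}$, and its closed fiber is the field $\kappa(x)$. Hence $R$ is regular. Its generic point $c$ lies in the generic fiber of $S\to S_0$ and has codimension $r$ there, so it is a closed point of $C$. The fraction field of $R$ is $k(c)$ and its residue field is $\kappa(x)$. By Nishimura's lemma, $\cE$ has no $k(c)$-point.

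Assume finally that $C$ is a curve. By properness, a $K_c$-point of $E$ would specialize to a $k(c)$-point of $\cE_c$. So $E(K_c)=\emptyset$, and no nontrivial torsor belongs to $\Sha_C(A)$.
\end{proof}

\end{document}
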